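\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LP}{\mathrm{LP}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Cont}{\mathcal{C}}
\DeclareMathOperator{\rt}{root}
\DeclareMathOperator{\nxt}{next}
\newcommand{\topic}[1]{\medskip\noindent\textbf{#1.}}

\title[Metric survivable network design]{A Constant-Factor Approximation for Metric\\ Vertex-Connectivity Survivable Network Design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In vertex-connectivity survivable network design, every pair of points $s,t$ asks for $r(s,t)$ internally disjoint paths, and we look for a cheapest graph that provides them. For general costs the problem is very hard to approximate. For metric costs the best known ratio, due to Cheriyan and Vetta (2005), is $O(\log r_{\max})$. We give a deterministic polynomial-time algorithm with a constant ratio, for arbitrary requirements. The guarantee holds against the linear programming relaxation for edge-disjoint paths. Thus, for simple graphs in a metric space, vertex connectivity costs at most a constant factor more than edge connectivity. The method handles all requirements at once, as Alonso's sparse multicover bifiltration does for densities, and it extends to the prize-collecting problem.
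\end{abstract}

\maketitle

\section{Introduction}

Our goal is to connect the points of a metric space cheaply when different pairs of points must survive different numbers of vertex failures. Let $(X,d)$ be a metric space with $n$ points, where we allow distinct points to be at distance zero. Every pair $\{s,t\}$ has a \emph{requirement} $r(s,t)\in\{0,\dots,n-1\}$. A simple graph $H$ on $X$ is \emph{feasible} if
\[
 \kappa_H(s,t)\ge r(s,t)\quad\text{for all } s\ne t,
\]
where $\kappa_H(s,t)$ is the maximum number of internally vertex-disjoint paths between $s$ and $t$. The edge $st$, if present, counts as one path. The \emph{cost} $d(H)$ is the total length of the edges, and $\OPT$ is the least cost of a feasible graph. This is the \emph{metric vertex-connectivity survivable network design problem}.

Cheriyan and Vetta~\cite{CV} gave a constant-factor approximation for the case in which all pairs in a set of terminals have about the same requirement. From it they derived an $O(\log r_{\max})$-approximation for the general problem, where $r_{\max}$ is the largest requirement. To our knowledge this has remained the best ratio, and it has been open whether a constant is possible.

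We show that it is. For a nonnegative vector $x$ indexed by pairs of points, write $d(x)=\sum_{uv}d(u,v)x_{uv}$, and let $x(\delta(U))$ be the sum of $x$ over the pairs with exactly one point in $U$. Put
\begin{equation}\label{eq:lp}
 \LP\coloneqq\min\bigl\{d(x) : 0\le x\le 1,\ x(\delta(U))\ge r(s,t)\text{ whenever } s\in U,\ t\notin U\bigr\}.
\end{equation}
This program asks only for fractional \emph{edge}-disjoint paths, so $\LP\le\OPT$. In polynomial time we construct a feasible graph $H$ with
\[
 d(H)\le C\cdot\LP
\]
for an absolute constant $C$ (Theorem~\ref{thm:main}). The constant is large and we do not optimize it. A ratio arbitrarily close to $1$ is impossible unless $\mathrm P=\mathrm{NP}$, since the problem contains metric Steiner tree~\cite{BP}.

The natural plan is to surround a point of requirement about $k$ by a ball with $\Theta(k)$ points, and to use this ball as a single node that is hard to destroy. One would then connect the balls by edge-disjoint paths. The difficulty is that balls for different values of $k$ overlap. A point may lie in $\log r_{\max}$ of them, and its failure damages them all.

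We resolve this with a single family of balls that, as in Alonso's sparse multicover bifiltration~\cite{Alonso}, serves all values of $k$. Each point is counted by one ball only, which gives the balls \emph{covering weights}. A ball may disappear, and a \emph{covering map} then hands its duties to a later ball. In our setting a ball disappears when its covering weight drops below half of its size (Definition~\ref{def:covering}). The survivors have disjoint sets of points in which to carry traffic. A packing argument over both parameters, the radius and the number of points, pays for all balls at once (Theorem~\ref{thm:packing}).

\subsection{Motivation and related work}

With edge-disjoint paths, survivable network design has a $2$-approximation for arbitrary costs, by Jain~\cite{Jain}. The same holds for the intermediate notion of element connectivity~\cite{FJW}. Vertex connectivity behaves differently. With arbitrary costs it is hard to approximate within $2^{\log^{1-\varepsilon}n}$~\cite{KKL} and within a fixed power of $r_{\max}$~\cite{CCK}, under standard assumptions. Chuzhoy and Khanna~\cite{CK} give the ratio $O(r_{\max}^3\log n)$. For the uniform case, in which all pairs have the same requirement $k$, Belgi and Nutov~\cite{BN} recently obtained a constant ratio.

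\topic{Metric costs}
The uniform case has ratio $2+(k-1)/n$ in metric spaces, by Kortsarz and Nutov~\cite{KN}, following Khuller and Raghavachari~\cite{KR}. In Euclidean space there are approximation schemes for some small requirements~\cite{CLZ}. The closest work is that of Cheriyan and Vetta~\cite{CV}. They also prove that a $k$-vertex-connected spanning graph costs at most a constant times as much as a simple $k$-edge-connected one. Theorem~\ref{thm:main} extends this to arbitrary requirements. Our nets, our stars and the degree lower bound in Section~\ref{sec:lower} follow their approach to a single value of $k$. What is new is the way different values share the points and the cost.

The constraint $x\le1$ in~\eqref{eq:lp} cannot be dropped. If $r(s,t)=2$ and all other points are far from $s$ and $t$, then two parallel edges are much cheaper than any feasible graph.

\topic{Sparsification}
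Letting balls disappear in favour of nearby ones goes back to Sheehy~\cite{Sheehy} and to Cavanna, Jahanseir and Sheehy~\cite{CJS}. Alonso~\cite{Alonso} added the covering map and the covering weights, and so approximated the sets covered by $k$ balls for all $k$ simultaneously, with size independent of $k$. We borrow the aim of treating all $k$ at once and the names of these two notions, which ours resemble, but use no theorem from these papers. In particular, we need no bound on the dimension of $X$.

\topic{Other tools}
We use Jain's algorithm and Mader's splitting-off theorem~\cite{Mader}, the latter to control degrees as Goemans and Bertsimas~\cite{GB} do. We also use expanders of bounded degree, which are a classical way of keeping most of a network connected after failures; see~\cite{Upfal}.

\section{A sparse family of balls}

A \emph{demand} is a pair $\{s,t\}$ with $r(s,t)\ge1$. Its \emph{order} is the power of two $k$ with $k\le r(s,t)<2k$. Throughout, $k$ denotes a power of two. Let $T_k$ be the set of points that belong to a demand of order $k$. For $v\in T_k$, let $r_k(v)$ be the largest requirement of such a demand at $v$. Thus $k\le r_k(v)\le 2k-1$.

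\subsection{Nets}

For every $c\in X$, fix a list of the points of $X$ by nondecreasing distance from $c$, starting with $c$. Let $N_m(c)$ consist of the first $m$ points, and let $\rho_m(c)$ be the distance from $c$ to the $m$-th. For $m>n$ we put $\rho_m(c)=\infty$. In the language of~\cite{Alonso}, $\rho_m(c)$ is the radius at which $c$ enters the $m$-cover. We use two facts repeatedly:
\begin{itemize}
\item for $m\le n$, the function $\rho_m$ is $1$-Lipschitz;
\item for all $m$, fewer than $m$ points are at distance less than $\rho_m(c)$ from $c$.
\end{itemize}
For $1\le r\le n-1$ and $k\le n-1$, let
\[
 D_r(v)\coloneqq\sum_{m=1}^{r+1}\rho_m(v),\qquad \sigma_k(v)\coloneqq\rho_{\lceil k/2\rceil}(v).
\]
So $D_r(v)$ is the total distance from $v$ to its $r$ nearest other points. At least $k/2$ terms of $D_k(v)$ are at least $\sigma_k(v)$, hence
\begin{equation}\label{eq:sigma}
 k\,\sigma_k(v)\le 2D_k(v).
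\end{equation}

For each $k$, scan $T_k$ by nondecreasing $\sigma_k$. Select a point $v$ unless some point $c$ selected earlier satisfies $d(v,c)\le2\sigma_k(v)$.

\begin{definition}
Every selected point $c$ gives a \emph{site} $p=(c,k)$, with \emph{center} $c_p=c$ and \emph{order} $k_p=k$. We write $\sigma_p=\sigma_k(c)$ and $d(p,q)=d(c_p,c_q)$. The \emph{core} $Z_p$ is the closed ball of radius $\sigma_p$ around $c_p$.

For $v\in T_k$, let $\pi_k(v)$ be the site of $v$ if $v$ is selected, and otherwise the site of a point that prevented its selection. Let $r_p$ be the maximum of $r_k(v)$ over all $v$ with $\pi_k(v)=p$.
\end{definition}

By construction,
\begin{equation}\label{eq:net}
 d(v,c_{\pi_k(v)})\le2\sigma_k(v),\qquad\text{and}\qquad d(p,q)>2\max(\sigma_p,\sigma_q)
\end{equation}
for distinct sites $p,q$ of the same order. Thus cores of the same order are disjoint. Each core $Z_p$ has at least $k_p/2$ points.

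\subsection{Links}

Two distinct sites $p,q$ of order $k$ form a \emph{link} if $p=\pi_k(s)$ and $q=\pi_k(t)$ for some demand $\{s,t\}$ of order $k$. The \emph{length} of the link is $d(p,q)$. We treat a link differently according to whether its length gives access to many spare points.

\begin{definition}
The \emph{outer radius} of a site is $R_p\coloneqq\rho_{22k_p}(c_p)$. A link $pq$ is \emph{short} if $d(p,q)<\frac12\min(R_p,R_q)$, and \emph{long} otherwise. The \emph{reach} $\ell_p$ is the minimum of $R_p$ and the length of the longest link at $p$. If $p$ has no link, then $\ell_p=0$.
\end{definition}

\begin{lemma}\label{lem:links}
Let $p$ be a site.
\begin{enumerate}
\item Fewer than $22k_p$ points are at distance less than $\ell_p$ from $c_p$.
\item There are fewer than $44$ short links at $p$, each of length at most $\ell_p$.
\item If $p$ has a long link, then $R_p\le3\ell_p<\infty$.
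\end{enumerate}
\end{lemma}
\begin{proof}
The first claim holds because $\ell_p\le R_p$.

Let $pq$ be short. Then $d(p,q)\le\ell_p$ by definition. By~\eqref{eq:net}, every point of $Z_q$ is within $\frac32d(p,q)<R_p$ of $c_p$. For different $q$ these cores are disjoint and have at least $k_p/2$ points each, while their union has fewer than $22k_p$ points. This proves the second claim.

Let $pq$ be long. Then $22k_p\le n$ and $\min(R_p,R_q)\le2d(p,q)$. The Lipschitz property gives $R_p\le3d(p,q)$, and the third claim follows.
\end{proof}

\subsection{Covering map}

A \emph{station} is a site $p$ with a long link. Its \emph{ports} and its \emph{lanes} are, respectively, the points of the disjoint sets
\[
 Y_p\coloneqq N_{2k_p}(c_p),\qquad K_p\coloneqq N_{22k_p}(c_p)\setminus N_{2k_p}(c_p).
\]
There are $2k_p$ ports and $20k_p$ lanes, all within $R_p$ of $c_p$. We list the stations of all orders in a single sequence, by nondecreasing order, with ties broken arbitrarily.

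\begin{definition}\label{def:covering}
The \emph{owner} of a lane $z$ is the last station $p$ with $z\in K_p$. The \emph{covering weight} of a station is the number of lanes that it owns. A station $p$ \emph{survives} if its covering weight is at least $10k_p$, and it is \emph{absorbed} otherwise.

If $z\in K_q$ is not owned by $q$, let $\nxt(q,z)$ be the first station after $q$ that has $z$ as a lane. The \emph{covering map} takes an absorbed station $q$ to a station $\Cont(q)$ of least outer radius among the stations $\nxt(q,z)$.
\end{definition}

The station $\Cont(q)$ comes after $q$. Iterating $\Cont$ therefore leads from any station $q$ to a survivor $\rt(q)$, and the order never decreases on the way. A survivor is its own root. Since $K_q$ and $K_{\Cont(q)}$ intersect,
\begin{equation}\label{eq:parent}
 d(q,\Cont(q))\le R_q+R_{\Cont(q)}.
\end{equation}
The radius $R_{\Cont(q)}$ may be far larger than $R_q$. The next lemma shows that this is harmless on average.

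\begin{lemma}\label{lem:covering}
Let $W\coloneqq\sum_p k_pR_p$, where $p$ ranges over all stations. Then
\[
 \sum_{q\text{ absorbed}}k_qR_{\Cont(q)}\le2W.
\]
\end{lemma}
\begin{proof}
An absorbed station $q$ has more than $10k_q$ lanes $z$ that it does not own. Summing over them gives $10k_qR_{\Cont(q)}\le\sum_zR_{\nxt(q,z)}$. For a station $p$ and a lane $z\in K_p$, at most one $q$ satisfies $\nxt(q,z)=p$. So the sum of the right sides over all $q$ is at most $\sum_p|K_p|R_p=20W$.
\end{proof}

\section{The network}

We build the network from three kinds of pieces: ladders, switches and a backbone. Ladders serve the short links, and the other two serve the long links.

\subsection{Ladders}

Demands of the same order can have different requirements. We cannot round them up, because $D_{r+1}(v)$ can be much larger than $D_r(v)$. A ladder serves all values at once.

\begin{lemma}\label{lem:ladder}
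Let $c,c'\in X$ and $h\le n$. There is a set of edges of total length at most
\[
 \sum_{m=1}^h\bigl(\rho_m(c)+d(c,c')+\rho_m(c')\bigr)
\]
that contains, for every $m\le h$, a perfect matching between $N_m(c)\setminus N_m(c')$ and $N_m(c')\setminus N_m(c)$.
\end{lemma}
\begin{proof}
Start with the empty matching for $m=0$. To pass from $m-1$ to $m$, keep the matching edges whose ends both remain in the two set differences. Let $a$ be the $m$-th point in the list of $c$. If $a\notin N_{m-1}(c')$, then only $a$ can be unmatched in $N_m(c)\setminus N_m(c')$. Otherwise only the former partner of $a$ can be. The two differences have equal size, so at most one new edge completes the matching. This edge joins $N_m(c)$ to $N_m(c')$, so its length is at most the $m$-th term of the sum.
\end{proof}

We call this set of edges a \emph{ladder of height $h$} between $c$ and $c'$.

\subsection{Switches}

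A graph on a set $K$ is a \emph{switch} if the following holds. For every $S\subset K$ with $|S|<|K|/4$, the graph without $S$ has a component that contains all but at most $2|S|$ points of $K$. This component has more than $|K|/2$ points, so it is unique. We call it the \emph{giant}.

\begin{lemma}\label{lem:switch}
On every finite set one can construct, in polynomial time, a switch whose degree is bounded by an absolute constant.
\end{lemma}
\begin{proof}
Let $m=|K|$. For an absolute constant $\gamma>0$, one can construct a graph $E$ of bounded degree on $K$ in which every set $U$ with $|U|\le m/2$ has at least $\gamma|U|$ neighbors outside $U$. For instance, take a Margulis--Gabber--Galil expander with between $m$ and $4m$ vertices~\cite[Section~8]{HLW}, and merge its vertices into $m$ groups of size at most $4$. Fix an integer $j$ with $(1+\gamma)^j\ge2$. Join two points if their distance in $E$ is at most $2j$.

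Suppose that $K\setminus S$ is split into sets $A,B$ with no edge of the new graph between them. We claim that $\min(|A|,|B|)\le|S|$. The $j$-neighborhoods of $A$ and $B$ in $E$ are disjoint, and they lie in $A\cup S$ and $B\cup S$, respectively. One of them, say that of $A$, has at most $m/2$ points. By expansion it has at least $2|A|$ points, so $|A|\le|S|$.

Now let $|S|<m/4$. If some component has at least $(m-|S|)/2$ points, then by the claim the other components have at most $|S|$ points in total, as required. Otherwise the components can be grouped into two sets with at least $(m-|S|)/3>|S|$ points each. This contradicts the claim.
\end{proof}

\subsection{The backbone}\label{sec:backbone}

Let $V$ be the set of survivors. For distinct $p,q\in V$, put $f(p,q)=5k$, where $k$ is the largest order of a long link whose two sites have roots $p$ and $q$. If there is no such link, put $f(p,q)=0$. Let $f(p)=\max_qf(p,q)$, or $0$ if $p$ is the only survivor. Since taking roots does not decrease the order, $f(p)\le5k_p$.

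Let $F$ be the least value of $d(y)$ over the vectors $y\ge0$ that satisfy $y(\delta(U))\ge f(p,q)$ whenever $c_p\in U$ and $c_q\notin U$. We use two known results.
\begin{itemize}
\item (Jain~\cite{Jain}.) Given a multigraph with nonnegative costs and pairwise edge-connectivity requirements, one can find in polynomial time a subgraph that meets them and costs at most twice the optimum of the cut relaxation.
\item (Mader~\cite{Mader}.) If all degrees of a multigraph are even and $z$ has positive degree, then some two edges $zu,zv$ can be replaced by $uv$ without changing the edge connectivity between any two vertices other than $z$.
\end{itemize}

\begin{lemma}\label{lem:backbone}
In polynomial time one can find a loopless multigraph $M$ on $V$ such that
\begin{enumerate}
\item any two survivors $p,q$ are joined by $2f(p,q)$ edge-disjoint paths,
\item every survivor $p$ has degree at most $10k_p$, and
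\item $\sum_{pq\in M}d(p,q)\le4F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Run Jain's algorithm on $X$, with $\max f$ parallel copies of every pair, to connect distinct centers $c_p,c_q$ by $f(p,q)$ edge-disjoint paths. Double the result. The cost is at most $4F$. Add each $p\in V$ as a new vertex located at $c_p$, and join it to $c_p$ by $2f(p)$ edges of length zero. Now all degrees are even. A cut that separates $p$ from $q$ separates $p$ from $c_p$, or $c_p$ from $c_q$, or $c_q$ from $q$. So it has at least $2f(p,q)$ edges.

Apply Mader's theorem repeatedly, discarding loops, until every vertex of $X$ is isolated. This preserves the connectivities within $V$ and increases no degree. By the triangle inequality it does not increase the cost.
\end{proof}

\subsection{Putting the pieces together}

For every survivor $p$, fix a set $O_p\subset K_p$ of $10k_p$ lanes that it owns. These sets are pairwise disjoint.

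\begin{definition}\label{def:network}
The graph $H$ is the union of the following edges, with loops and repeated edges discarded.
\begin{enumerate}
\item \emph{Stars.} For every $k$ and $v\in T_k$, with $p=\pi_k(v)$, join $v$ to all of $N_{r_k(v)+1}(c_p)$.
\item \emph{Ladders.} For every short link $pq$, add a ladder of height $\min(r_p,r_q)+1$ between $c_p$ and $c_q$.
\item \emph{Stations.} For every station $p$, add a switch on $K_p$. Join each port of $p$ to two lanes of $p$, its \emph{partners}, so that no lane is a partner of two ports of $p$.
\item \emph{Tethers.} For every absorbed station $q$, choose $9k_q$ distinct lanes of $q$ and $9k_q$ distinct lanes of $\Cont(q)$, and join them in pairs.
\item \emph{Backbone.} For every survivor $p$, add a switch on $O_p$, and assign distinct points of $O_p$ to the edges of $M$ at $p$. For each edge of $M$, join the two points assigned to it.
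\end{enumerate}
\end{definition}

\begin{theorem}[Connectivity theorem]\label{thm:connectivity}
The graph $H$ is feasible.
\end{theorem}

We prove this in Section~\ref{sec:proof}, after bounding the cost.

\section{Cost}\label{sec:cost}

Fix an optimal solution $x$ of~\eqref{eq:lp}. We first bound the quantities that individual points can pay for, and then those that the cuts must pay for.

\subsection{Degrees}\label{sec:lower}

For $v\in T_k$, write $b_k(v)\coloneqq D_{r_k(v)}(v)$. By~\eqref{eq:sigma},
\begin{equation}\label{eq:budget}
 k\,\sigma_k(v)\le2b_k(v).
\end{equation}

\begin{lemma}\label{lem:degree}
$\sum_k\sum_{v\in T_k}b_k(v)\le6\,\LP$.
\end{lemma}
\begin{proof}
Fix a point $v$ whose largest requirement is $r\ge1$. Since $x(\delta(\{v\}))\ge r$ and $x\le1$, the pairs at $v$ contribute at least $D_r(v)$ to $d(x)$. The average $D_j(v)/j$ is nondecreasing in $j$, so $b_k(v)\le(r_k(v)/r)D_r(v)$. The largest order at $v$ contributes $r$ to $\sum_kr_k(v)$, and the smaller orders contribute at most $2r$ together. Hence $\sum_kb_k(v)\le3D_r(v)$. Sum over $v$, noting that every pair is counted twice.
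\end{proof}

\begin{lemma}\label{lem:stars}
The stars cost $O(\LP)$, and $\sum_pD_{r_p}(c_p)=O(\LP)$, where $p$ ranges over all sites.
\end{lemma}
\begin{proof}
Let $v\in T_k$, $p=\pi_k(v)$ and $r=r_k(v)$. By~\eqref{eq:net} and~\eqref{eq:budget},
\[
 (r+1)\,d(v,c_p)\le4k\,\sigma_k(v)\le8b_k(v).
\]
The Lipschitz property then gives $D_r(c_p)\le9b_k(v)$. The star of $v$ costs at most $(r+1)d(v,c_p)+D_r(c_p)\le17b_k(v)$. Both claims follow from Lemma~\ref{lem:degree}; for the second, take for each $p$ a point $v$ that attains $r_p$.
\end{proof}

\begin{lemma}\label{lem:xbar}
There is a vector $\bar x\ge0$ with $d(\bar x)\le25\,\LP$ such that $\bar x(\delta(U))\ge k$ whenever $pq$ is a link of order $k$ and $U$ separates $c_p$ from $c_q$.
\end{lemma}
\begin{proof}
Start from $x$. For every $k$ and every $v\in T_k$ that was not selected, add $k$ to the entry of the pair $\{v,c_{\pi_k(v)}\}$. This costs at most $2k\sigma_k(v)\le4b_k(v)$, and so at most $24\,\LP$ in total. If the link $pq$ comes from the demand $\{s,t\}$, then $U$ separates two consecutive terms of $c_p,s,t,c_q$. In each case $\bar x(\delta(U))\ge k$.
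\end{proof}

\subsection{Packing over radii and orders}

The following bound would lose a factor $\log r_{\max}$ if we proved it one order at a time. The loss is avoided because a site of large reach has about $k_p$ points both in its core and within its reach. Overlapping sites of similar reach must therefore have similar orders.

\begin{theorem}\label{thm:packing}
$\sum_pk_p\ell_p=O(\LP)$, where $p$ ranges over the sites of all orders.
\end{theorem}

Call a site \emph{wide} if $\ell_p>5\sigma_p$.

\begin{lemma}\label{lem:overlap}
Let $z\in X$ and $L>0$. The reaches of the wide sites $q$ with $z\in Z_q$ and $\ell_q\le L$ sum to at most $12L$.
\end{lemma}
\begin{proof}
These sites have distinct orders, because cores of the same order are disjoint. Let $q,q'$ be two of them with $\ell_{q'}\le2\ell_q$. Every point of $Z_{q'}$ is within $\sigma_q+2\sigma_{q'}<\ell_q$ of $c_q$. By Lemma~\ref{lem:links}(1), $k_{q'}/2<22k_q$, and so $k_{q'}\le32k_q$. Hence, for each $i\ge0$, at most $6$ of the sites have reach in $(L/2^{i+1},L/2^i]$. Sum over $i$.
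\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
If $p$ is not wide, then $k_p\ell_p\le10b_{k_p}(c_p)$ by~\eqref{eq:budget}. By Lemma~\ref{lem:degree}, these sites contribute at most $60\,\LP$.

Scan the wide sites by nonincreasing reach, as in the Vitali covering lemma. Keep $q$ if $d(p,q)\ge(\ell_p+\ell_q)/8$ for every $p$ kept earlier. Let $P$ be the set of kept sites. Assign a kept site to itself, and any other wide site to a kept site that excluded it. If $q$ is assigned to $p$, then $\ell_q\le\ell_p$ and $d(p,q)\le\ell_p/4$. So $Z_q$ lies in the open ball $B_p$ of radius $\ell_p$ around $c_p$, which has fewer than $22k_p$ points. Summing over the sites $q$ assigned to $p$, Lemma~\ref{lem:overlap} gives
\[
 \sum_qk_q\ell_q\le2\sum_q|Z_q|\,\ell_q=2\sum_{z\in B_p}\ \sum_{q:\,z\in Z_q}\ell_q\le528\,k_p\ell_p.
\]

It remains to bound $\sum_{p\in P}k_p\ell_p$, which we do by a standard moat argument. For $p\in P$, let $g_p(z)=\max(0,\ell_p/8-d(z,c_p))$. The site $p$ has a link $pq$ of length at least $\ell_p$. For $0<\tau<\ell_p/8$, the set $\{z:g_p(z)>\tau\}$ thus contains $c_p$ but not $c_q$. Applying Lemma~\ref{lem:xbar} and integrating over $\tau$, we get
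\[
 k_p\ell_p/8\le\sum_{uv}\bar x_{uv}\,|g_p(u)-g_p(v)|.
\]
We claim that $\sum_{p\in P}|g_p(u)-g_p(v)|\le d(u,v)$ for all $u,v$. By the choice of $P$, at most one of the functions is positive at any point. If at most one term of the sum is nonzero, the claim holds because $g_p$ is $1$-Lipschitz. Otherwise $g_p(u)>0$ and $g_{p'}(v)>0$ for distinct $p,p'\in P$, and the sum equals
\[
 (\ell_p+\ell_{p'})/8-d(u,c_p)-d(v,c_{p'})\le d(p,p')-d(u,c_p)-d(v,c_{p'})\le d(u,v).
\]
Therefore $\sum_{p\in P}k_p\ell_p\le8d(\bar x)\le200\,\LP$.
\end{proof}

\subsection{Total cost}

\begin{theorem}\label{thm:cost}
$d(H)=O(\LP)$.
\end{theorem}
\begin{proof}
We go through Definition~\ref{def:network}. The stars are covered by Lemma~\ref{lem:stars}.

By Lemmas~\ref{lem:ladder} and~\ref{lem:links}(2), the ladder of a short link $pq$ costs at most $D_{r_p}(c_p)+D_{r_q}(c_q)+2k_p\ell_p$. Every site has fewer than $44$ short links. So the ladders cost $O(\LP)$, by Lemma~\ref{lem:stars} and Theorem~\ref{thm:packing}.

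Lemma~\ref{lem:links}(3) and Theorem~\ref{thm:packing} give $W=O(\LP)$. The switches and the partner edges of a station $p$ consist of $O(k_p)$ edges of length at most $2R_p$, so they cost $O(W)$ in total. The tether of $q$ has at most $9k_q$ edges, each of length at most $2R_q+2R_{\Cont(q)}$ by~\eqref{eq:parent}. By Lemma~\ref{lem:covering}, the tethers also cost $O(W)$.

An edge $pq$ of $M$ gives an edge of length at most $R_p+d(p,q)+R_q$. By Lemma~\ref{lem:backbone}, these edges cost at most $4F+10W$. To bound $F$, start from $5\bar x$. For every absorbed $q$ with $c_q\ne c_{\Cont(q)}$, add $5k_q$ to the entry of the pair $\{c_q,c_{\Cont(q)}\}$. The resulting vector $y$ has $d(y)=O(\LP+W)$, by~\eqref{eq:parent} and Lemma~\ref{lem:covering}.

Let $pq$ be a long link of order $k$. A set $U$ that separates the centers of $\rt(p)$ and $\rt(q)$ separates the centers of two consecutive stations in
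\[
 \rt(p),\ \dots,\ \Cont(p),\ p,\ q,\ \Cont(q),\ \dots,\ \rt(q).
\]
All these stations have order at least $k$, so $y(\delta(U))\ge5k$. Hence $F\le d(y)=O(\LP)$.
\end{proof}

\section{Computation}

The vectors $x$ and $\bar x$ appear only in the analysis. There are $O(\log n)$ orders, and hence $O(n\log n)$ sites. The nets, links, owners and covering map are found by sorting distances and scanning lists. The proofs of Lemmas~\ref{lem:ladder} and~\ref{lem:switch} are constructive. In Lemma~\ref{lem:backbone} all requirements are $O(n)$, so the multigraph has polynomially many edges. Each splitting step removes at least one edge, and a suitable pair can be found by trying all pairs and computing maximum flows. Together with Theorems~\ref{thm:connectivity} and~\ref{thm:cost}, this gives our main result.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a deterministic polynomial-time algorithm with the following property. Given a metric space with $n$ points and requirements $r(s,t)\le n-1$, it returns a simple graph $H$ such that $\kappa_H(s,t)\ge r(s,t)$ for all $s\ne t$ and
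\[
 d(H)\le C\cdot\LP\le C\cdot\OPT.
\]
In particular, $\OPT$ is at most $C$ times the cost of any simple graph that has $r(s,t)$ edge-disjoint paths between every two points $s,t$.
\end{theorem}

\section{The connectivity theorem}\label{sec:proof}

We now prove Theorem~\ref{thm:connectivity}. Fix a demand $\{s,t\}$ of order $k$, and write $r=r(s,t)$, $p=\pi_k(s)$ and $q=\pi_k(t)$. If $p=q$ or $pq$ is short, we exhibit the paths. If $pq$ is long, we show that no small set separates $s$ from $t$.

\subsection{Short links}

\begin{lemma}\label{lem:short}
If $p=q$ or $pq$ is a short link, then $\kappa_H(s,t)\ge r$.
\end{lemma}
\begin{proof}
Let $A=N_{r+1}(c_p)$ and $B=N_{r+1}(c_q)$. Since $r\le r_k(s)$ and $r\le r_k(t)$, the stars join $s$ to all of $A\setminus\{s\}$ and $t$ to all of $B\setminus\{t\}$. There is a bijection $\varphi\colon A\to B$ that fixes $A\cap B$ and maps every other point to a neighbor in $H$. It is the identity if $p=q$. Otherwise it comes from the ladder, whose height is at least $r+1$.

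The $r+1$ sets $\{a,\varphi(a)\}$ are pairwise disjoint. For each of them the sequence $s,a,\varphi(a),t$ is a walk, once consecutive repetitions are removed. This walk contains a path from $s$ to $t$ whose interior lies in $\{a,\varphi(a)\}$. These paths are internally disjoint, and two of them coincide only if both are the edge $st$. That can happen only for sets that contain $s$ or $t$, and there are at most two such sets. So at least $r$ of the paths are distinct.
\end{proof}

\subsection{Giants}

From now on $pq$ is long, so $p$ and $q$ are stations. Let $S\subset X$ with $|S|\le2k$, and let $u$ be any station of order at least $k$. Then $|S\cap K_u|<|K_u|/4$, so the switch on $K_u$ has a giant $G_u(S)$ after $S$ is removed. It satisfies
\begin{equation}\label{eq:giant}
 |K_u\setminus G_u(S)|\le2|S\cap K_u|\le4k.
\end{equation}
If $S\subset S'$ and $|S'|\le2k$, then $G_u(S')\subset G_u(S)$, because both contain more than half of $K_u$.

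The first lemma takes us from $s$ into its station. It must lose nothing, since $s$ may have only $r$ neighbors.

\begin{lemma}\label{lem:entry}
If $s\notin S$ and $|S|<r$, then $s$ is connected to $G_p(S)$ in $H-S$. The same holds for $t$ and $q$.
\end{lemma}
\begin{proof}
Since $r_k(s)+1\le2k$, the star of $s$ gives it at least $r$ neighbors in $Y_p$. At least $r-|S\cap Y_p|$ of them lie outside $S$. If $s$ is not connected to $G_p(S)$, then both partners of each such neighbor lie in $K_p\setminus G_p(S)$. By~\eqref{eq:giant},
\[
 2\bigl(r-|S\cap Y_p|\bigr)\le2|S\cap K_p|.
\]
As $Y_p$ and $K_p$ are disjoint, this gives $|S|\ge r$, a contradiction.
\end{proof}

The second lemma takes us from one station to the other. The backbone path may pass through stations of order much smaller than $k$, which $S$ can destroy completely. This is where we use that the survivors own disjoint sets.

\begin{lemma}\label{lem:transit}
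If $|S|\le2k$, then $G_p(S)$ and $G_q(S)$ lie in the same component of $H-S$.
\end{lemma}
\begin{proof}
Let $u$ be an absorbed station of order at least $k$. Its tether consists of $9k_u>8k$ pairs. By~\eqref{eq:giant}, at most $4k$ of them have their first point outside $G_u(S)$, and at most $4k$ have their second point outside $G_{\Cont(u)}(S)$. The two points of any remaining pair are equal or adjacent. So $G_u(S)$ and $G_{\Cont(u)}(S)$ lie in the same component of $H-S$.

It therefore suffices to connect $G_{p'}(S)$ to $G_{q'}(S)$, where $p'=\rt(p)$ and $q'=\rt(q)$. We may assume that $p'\ne q'$.

Let $u$ be a survivor of any order. If $|S\cap O_u|<|O_u|/4$, call a point of $O_u$ \emph{good} if it lies in the giant of the switch on $O_u$ after $S$ is removed. All other points of $O_u$ are \emph{bad}; in particular all are bad if $|S\cap O_u|\ge|O_u|/4$. In either case $O_u$ has at most $4|S\cap O_u|$ bad points, and its good points are connected to each other in $H-S$. Since the sets $O_u$ are disjoint, there are at most $4|S|\le8k$ bad points in total.

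Each point is assigned to at most one edge of $M$, and $M$ has $2f(p',q')\ge10k$ edge-disjoint paths from $p'$ to $q'$. So on one of these paths all assigned points are good. Following it, we connect the good points of $O_{p'}$ to those of $O_{q'}$ in $H-S$.

Finally, let $u\in\{p',q'\}$. Then $k_u\ge k$, so $|S|<|O_u|/4$, and $O_u$ has at least $10k_u-4k>4k$ good points. By~\eqref{eq:giant}, one of them lies in $G_u(S)$.
\end{proof}

\subsection{Completing the proof}

By Lemma~\ref{lem:short}, only the case of a long link remains. Suppose that $\kappa_H(s,t)<r$.

If $st$ is not an edge of $H$, then by Menger's theorem some $S\subset X\setminus\{s,t\}$ with $|S|<r$ separates $s$ from $t$. This contradicts Lemmas~\ref{lem:entry} and~\ref{lem:transit}.

If $st$ is an edge, then some $S\subset X\setminus\{s,t\}$ with $|S|\le r-2$ separates $s$ from $t$ in the graph $H$ without that edge. Put $S'=S\cup\{s,t\}$, so that $|S'|\le2k$. By Lemma~\ref{lem:entry}, the point $s$ is connected in $H-(S\cup\{t\})$ to $G_p(S\cup\{t\})$, and hence to its subset $G_p(S')$. Likewise $t$ is connected to $G_q(S')$ in $H-(S\cup\{s\})$. By Lemma~\ref{lem:transit}, $G_p(S')$ and $G_q(S')$ are connected in $H-S'$. These three connections avoid $S$ and the edge $st$, a contradiction. This proves Theorem~\ref{thm:connectivity}.\qed

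\section{Prize-collecting networks}

In the \emph{prize-collecting} problem each demand has a penalty $w(s,t)\ge0$. We minimize $d(H)$ plus the penalties of the demands with $\kappa_H(s,t)<r(s,t)$. Because Theorem~\ref{thm:main} compares against a linear program, it combines with the usual threshold rounding~\cite{BGSW}; see~\cite{HKKN} for prize-collecting problems with higher connectivity.

\begin{theorem}
The prize-collecting problem with metric costs has a polynomial-time $2C$-approximation, where $C\ge1$ is the constant of Theorem~\ref{thm:main}.
\end{theorem}
\begin{proof}
Minimize $d(x)+\sum w(s,t)z_{st}$ over $0\le x,z\le1$, subject to the following condition. For each demand there is a flow of value $(1-z_{st})r(s,t)$ from $s$ to $t$ that sends at most $\min(x_e,1-z_{st})$ along each pair $e$. This is a linear program of polynomial size. It is a relaxation, as one sees by setting $z_{st}=1$ on the demands that a solution leaves unsatisfied.

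Take an optimal solution and discard the demands with $z_{st}>1/2$. Their penalties sum to at most $2\sum w(s,t)z_{st}$. For any other demand, dividing its flow by $1-z_{st}$ gives a flow of value $r(s,t)$ within the capacities $\min(2x_e,1)$. These capacities are therefore feasible in~\eqref{eq:lp} for the remaining demands, and Theorem~\ref{thm:main} satisfies those demands at cost at most $2C\,d(x)$.
\end{proof}

\end{document}
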